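\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\crad}{crad}
\DeclareMathOperator{\dv}{div}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\sa}{\mathsf{a}}

\title{Quantum circle patterns converge to Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Faddeev--Volkov model is a probability measure on the radii of a circle pattern with prescribed intersection angles. Its classical action is the hyperbolic volume functional. We determine its scaling limit for every value $b>0$ of the quantum parameter. On any isoradial pattern with bounded angles, periodic or not, and in any Jordan domain, the logarithmic radii converge to the Gaussian free field, with an explicit variance independent of the pattern. Their normalized exponentials converge to Gaussian multiplicative chaos in the whole subcritical range. For $b<1$, on the square grid and on every other pattern with one orbit of circles, the areas of the circles converge after multiplication by a single constant to the Liouville quantum gravity measure with $\gamma=2b$.
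\end{abstract}
\maketitle

\section{Introduction}

A metric $e^{2u}|dz|^2$ in the plane is flat exactly when $u$ is a critical point of the Dirichlet energy. Liouville quantum gravity replaces the critical point by the Gibbs measure of that energy. The conformal factor becomes a Gaussian free field $h$, and the area form becomes a random measure $e^{\gamma h}d^2z$ with $0<\gamma<2$ \cite{Kahane,DS,BP}.

Circle patterns discretize the first statement. With the intersection angles fixed, the logarithmic radii play the role of $u$, and flat patterns are the critical points of a hyperbolic volume functional \cite{Rivin,BS}. Lam \cite{Lam} extended this principle to infinite patterns, parameterized their deformations of finite energy by $H^{1/2}(\partial\mathbb D)$, and suggested circle patterns as a discrete model for Liouville quantum gravity. A natural Gibbs measure for this purpose comes from the work of Bazhanov, Mangazeev and Sergeev \cite{BMS}. They showed that the integrable lattice model of Faddeev and Volkov \cite{FV} has the volume functional as its classical action, and they asked which aspects of conformal field theory carry over to the discrete setting. In this paper we identify the scaling limit of their model.

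\begin{definition}
Fix $\epsilon_0>0$. A \emph{rhombic tiling} is an edge-to-edge tiling of the plane by rhombi of side $\delta$ with all angles in $[\epsilon_0,\pi-\epsilon_0]$. Its vertices are colored alternately black and white, and $F$ denotes the set of black ones. For a rhombus $e$, let $\theta_e$ be its angle at the black corners. For $x\in F$, the \emph{face} $C_x$ is the closed polygon bounded by the white diagonals of the rhombi at $x$.
\end{definition}

The circles of radius $\delta$ about the black vertices form an isoradial circle pattern with intersection angles $\Theta_e=\pi-\theta_e$. For $b>0$ put $Q=b+b^{-1}$ and
\begin{equation}\label{eq:W}
W_\theta(s)=\exp\Big(-\int_0^\infty(1-\cos 2sw)\frac{\sinh(Q\theta w/\pi)}{\sinh(bw)\sinh(w/b)}\frac{dw}{w}\Big),\qquad 0<\theta<\pi .
\end{equation}
This is the Faddeev--Volkov weight of \cite[Section 2]{BMS}, normalized by $W_\theta(0)=1$.

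\begin{definition}
For a finite set $A\subset F$, the \emph{Faddeev--Volkov field} is the random function $h:F\to\mathbb R$ that vanishes off $A$ and has density proportional to
\[
\prod_{e}W_{\theta_e}\Big(\frac{h_x-h_y}{2\pi}\Big),
\]
where $x,y$ are the black corners of $e$. The associated \emph{quantum circle pattern} has intersection angles $\Theta$ and radii $R_x=\delta e^{bh_x}$.
\end{definition}

Gluing kites with these radii gives a random flat metric with cone points at the centers of the circles. As $b\to0$, the density behaves like $\exp(-\mathcal W^*(bh)/2\pi b^2)$, where $\mathcal W^*$ is the relative volume functional of \cite{Lam}; see \cite[Section 4]{BMS}. The potential $-\log W_\theta$ grows only linearly, and it is not convex when $\theta$ is close to $\pi$.

Let $D$ be a bounded Jordan domain. For each $\delta>0$ let $\TT_\delta$ be any rhombic tiling of side $\delta$. Let $h_\delta$ be the Faddeev--Volkov field on $A_\delta=\{x: C_x\subset D\}$, extended to be constant on each face. Let $h$ be the Gaussian free field whose covariance is the Dirichlet Green function $G_D(z,z')=-\log|z-z'|+O(1)$.

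\begin{theorem}\label{thm:GFF}
For every $b>0$ and $s>0$, the field $h_\delta$ converges in law to $h$ in $H^{-s}(\mathbb C)$ as $\delta\to0$.
\end{theorem}

Thus the limit is conformally invariant, and it does not depend on the tilings. The next theorem concerns exponentials of the field at single circles, with no smoothing. Let $M_\gamma$ be the Gaussian multiplicative chaos $e^{\gamma h-\gamma^2\EE h^2/2}d^2z$.

\begin{theorem}\label{thm:LQG}
For every $b>0$ and $\gamma\in(0,2)$, the measures
\[
M_\delta=\sum_{x\in A_\delta}|C_x|\,\frac{e^{\gamma h_\delta(x)}}{\EE e^{\gamma h_\delta(x)}}\,\delta_x
\]
converge in law to $M_\gamma$ in the weak topology, jointly with $h_\delta\to h$.
\end{theorem}

When all circles are equivalent under symmetries, as for the square, rectangular, triangular and hexagonal lattices, one normalizing constant suffices. We write $\crad(z)$ for the conformal radius of $D$ at $z$. Then $\crad^{\gamma^2/2}M_\gamma$ is the Liouville quantum gravity measure of \cite{DS}.

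\begin{corollary}\label{cor:area}
Let $\TT_\delta=\delta\TT$, where the symmetries of $\TT$ act transitively on $F$. Let $0<b<1$ and $\gamma=2b$. There are constants $Z_\delta$ such that, jointly with $h_\delta\to h$,
\[
Z_\delta^{-1}\sum_{x\in A_\delta}\pi R_x^2\,\delta_x\longrightarrow \crad^{\gamma^2/2}M_\gamma\qquad\text{in law}.
\]
\end{corollary}

Note that $Q=\gamma/2+2/\gamma$. So the parameter $b$ of the lattice weights is exactly the parameter of Liouville theory.

The proof has three parts. First, the field is Gaussian given certain random edge weights. Their law is self-dual and satisfies a Poincar\'e inequality (Section \ref{sec:weights}). Second, the effective conductivity of these weights is the identity on every rhombic tiling (Section \ref{sec:cond}). No ergodic theorem is available on a general tiling. Instead we use the star--triangle relation to rearrange a large patch into finitely many periodic pieces, while keeping one chosen vertex fixed. Third, the Poincar\'e inequality and an explicit flow control the Green function on the diagonal, which gives the chaos (Section \ref{sec:LQG}).

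\subsection{Further related work}\leavevmode

\noindent\textbf{Integrable models.}
The invariance of correlations under star--triangle moves is due to Baxter \cite{Baxter}. It has been used to prove rotation invariance for random-cluster models \cite{DKKMO}, and their universality on bi-periodic isoradial graphs \cite{HM}. Free field limits of the six-vertex model on square and rectangular lattices were obtained recently \cite{DKLM,ADHLM}. For the Faddeev--Volkov model, the duality and the free energy of a tilted lattice are discussed in \cite{SUSY} under an assumption on the thermodynamic limit. We know of no earlier proof of its scaling limit in a domain.

\noindent\textbf{Gradient fields.}
Free field limits on $\mathbb Z^d$ are known for uniformly convex potentials \cite{NS} and for several classes of mixtures \cite{BSp,Ye,BCS}. There the variance is not explicit. We use the random conductance representation of Biskup and Koteck\'y \cite{BK}, whose monotonicity and duality were developed by Buchholz \cite{Buchholz}. The use of log-concavity in the logarithms of the conductances is due to Brydges and Spencer \cite{BrS}. The determination of a planar conductivity by self-duality goes back to Keller \cite{Keller}.

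\noindent\textbf{Random circle packings.}
Holden and Yu \cite{HY} obtain Liouville quantum gravity from circle packings of tree-weighted planar maps. In their model the combinatorics is random. Here it is fixed, and only the radii fluctuate.

\section{Background}

Until Proposition \ref{prop:Gconv} the rhombi have side $1$. Constants may depend on $b$ and $\epsilon_0$. Since \eqref{eq:W} is unchanged by $b\mapsto1/b$, we assume $b\le1$.

\subsection{The weights}
We use two identities from \cite[Section 2]{BMS}. Both hold up to positive factors depending only on the angles:
\begin{gather}
\int_{\mathbb R}W_\theta(s)e^{2\pi\mathbf i st}\,ds\propto W_{\pi-\theta}(t),\label{eq:fourier}\\
\int_{\mathbb R}\prod_{k=1}^3W_{\theta_k}(s-s_k)\,ds\propto\prod_{k=1}^3W_{\pi-\theta_k}(s_{k+1}-s_{k+2})\quad\text{if }\theta_1+\theta_2+\theta_3=2\pi.\label{eq:star}
\end{gather}
The indices in the star--triangle relation \eqref{eq:star} are taken modulo $3$.

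\subsection{Energy and the pairing}
The black diagonals form the \emph{black graph}, and the white diagonals form its dual. If $e$ has corners $x,i,y,j$ in counterclockwise order with $x,y$ black, we put $du_e=u_y-u_x$ and $dv_e=v_j-v_i$ for functions $u$ on black and $v$ on white vertices. We write $\ell_\xi(z)=\xi\cdot z$, and $\xi^\perp$ for the rotation of $\xi$ by $\pi/2$.

A \emph{patch} $P$ is a finite set of rhombi, identified with its union. Its area is $|P|$, and $P^\circ$ is the set of black vertices in its interior. A \emph{disk patch} is a patch homeomorphic to a closed disk. A \emph{block of size $L$} consists of the rhombi whose centers lie in a half-open square of side $L$.

For positive edge weights $c$, put
\[
\En_{c,P}(u)=\sum_{e\in P}c_e(du_e)^2,\qquad [u,v]_P=\sum_{e\in P}du_e\,dv_e .
\]
The second expression is the pairing of \cite{Lam}. We have
\begin{equation}\label{eq:defect}
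\En_{c,P}(u)+\En_{1/c,P}(v)-2[u,v]_P=\sum_{e\in P}(c_e^{1/2}du_e-c_e^{-1/2}dv_e)^2\ge0 .
\end{equation}
The product $du_e\,dv_e$ is a sum of four terms, one for each side of $e$, and the terms of interior sides cancel. So $[u,v]_P$ depends only on boundary values, and it is a Riemann sum for $\oint u\,dv$. For Lipschitz functions $\Phi,\Psi$ this gives
\begin{equation}\label{eq:stokes}
[\Phi,\Psi]_P=\int_Pd\Phi\wedge d\Psi+O\big(\|\nabla\Phi\|_\infty\|\nabla\Psi\|_\infty\operatorname{length}(\partial P)\big).
\end{equation}

The rhombi meeting a circle form a connected part of the black graph. Suppose that two black paths cross a round annulus of width $r\ge1$, with $u\ge M$ on one and $u\le m$ on the other. Averaging over concentric circles gives
\begin{equation}\label{eq:cross}
M-m\le \frac Cr\sum_{e\text{ meets the annulus}}|du_e| .
\end{equation}

\subsection{Flips and train tracks}
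A \emph{flip} exchanges the two tilings of a hexagon by three rhombi. A \emph{track} is a maximal chain of rhombi glued along parallel sides. We use the following two results.
\begin{enumerate}
\item[(T1)] Any two tilings of a simple polygon by unit rhombi are connected by flips \cite{Kenyon,Elnitsky}.
\item[(T2)] A disk patch in a rhombic tiling with finitely many directions can be completed to a convex polygon by adding finitely many rhombi, not necessarily those of the tiling \cite[Lemmas 4.2 and 4.3]{dT}.
\end{enumerate}

\section{Random edge weights}\label{sec:weights}

\subsection{The weight as a mixture of Gaussians}

\begin{lemma}\label{lem:mix}
There is an infinitely divisible law $\rho_\theta$ on $(0,\infty)$, with L\'evy measure $k_\theta(t)\,dt/t$, such that $W_\theta(s)=\int e^{-\pi cs^2}\rho_\theta(dc)$. It has the following properties.
\begin{enumerate}[(a)]
\item The image of $c^{-1/2}\rho_\theta(dc)$ under $c\mapsto1/c$ is proportional to $\rho_{\pi-\theta}$.
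\item The integral $\int e^{\pi j^2c}\rho_\theta(dc)$ is locally bounded on $\{0\le j<Q(\pi-\theta)/2\pi\}$.
\item There is $\lambda>0$ such that for $\theta\in[\epsilon_0,\pi/2]$ and $t>0$,
\[
-k_\theta'(t)\ge2\lambda k_\theta(t),\qquad |\partial_\theta k_\theta(t)|\le Ct|k_\theta'(t)| .
\]
For these $\theta$ we also have $k_\theta(t)\asymp t^{-1/2}$ on $(0,1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $a=Q\theta/2\pi$. Let $\Omega$ run over the numbers $(m+\frac12)b+(n+\frac12)/b$ with $m,n\ge0$. The smallest is $Q/2>a$, and
\[
g(w):=\frac{\sinh2aw}{\sinh(bw)\sinh(w/b)}=2\sum_\Omega\big(e^{-2(\Omega-a)w}-e^{-2(\Omega+a)w}\big).
\]
For $y>0$, both $\int_0^\infty(1-\cos2sw)2e^{-2yw}dw/w$ and $\int_0^\infty(1-e^{-\pi ts^2})e^{-\pi y^2t}dt/t$ equal $\log(1+s^2/y^2)$. Hence
\[
-\log W_\theta(s)=\int_0^\infty(1-e^{-\pi ts^2})k_\theta(t)\frac{dt}t,\qquad k_\theta(t)=\sum_\Omega\big(e^{-\pi(\Omega-a)^2t}-e^{-\pi(\Omega+a)^2t}\big)>0 .
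\]
The L\'evy--Khintchine formula gives $\rho_\theta$. It has no atom at $0$ because $W_\theta(\infty)=0$. Statement (a) follows from \eqref{eq:fourier}, since the Fourier transform of $e^{-\pi cs^2}$ is $c^{-1/2}e^{-\pi t^2/c}$. As $t\to\infty$, the term $e^{-\pi(Q/2-a)^2t}$ dominates $k_\theta$ and its first derivatives, locally uniformly in $\theta$. This proves (b), and it proves (c) for $t$ larger than some constant $t_0\geq1$.

Now let $\theta\le\pi/2$, so that $2a\le1/b$. The identity
\[
e^{-2yw}=\frac w\pi\int_0^\infty e^{-\pi y^2t-w^2/\pi t}\,t^{-3/2}dt
\]
gives
\[
\frac{wg(w)}{w^2}=\frac2\pi\int_0^\infty\tau^{-1/2}k_\theta(1/\tau)\,e^{-w^2\tau/\pi}d\tau .
\]
By the product formula for $\sinh$, the function
\[
wg(w)=\frac{w}{\sinh bw}\cdot\frac{\sinh2aw}{\sinh(w/b)}
\]
is $2a$ times a product of factors $(1+pw^2)/(1+qw^2)$ with $0\le p\le q$. So it is the Laplace transform, in the variable $w^2$, of a finite positive measure. Dividing by $w^2$ gives the Laplace transform of the distribution function of that measure. Therefore $\sqrt t\,k_\theta(t)$ is bounded and non-increasing. For $t\le t_0$ this yields $-tk_\theta'\ge k_\theta/2\ge t^{-1/2}/C$. In the same range $|\partial_\theta k_\theta|\le Ct\sum_\Omega\Omega e^{-\pi\Omega^2t/4}\le Ct^{-1/2}$. This completes (c).
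\end{proof}

Let $H$ be a finite connected subgraph of the black graph, and let $S$ be a non-empty set of its vertices, called \emph{pinned}. Let $\Delta_c$ be the positive Laplacian of $H$ with weights $c$, acting on functions that vanish on $S$. Define the probability measure
\[
\mu_{H,S}(dc)\propto(\det\Delta_c)^{-1/2}\prod_e\rho_{\theta_e}(dc_e).
\]
For finite $A\subset F$, we write $\mu_A$ for this measure when $H$ is large and all vertices outside $A$ are pinned. Rhombi with no corner in $A$ then have independent weights. Lemma \ref{lem:mix} shows:
\begin{quote}
the Faddeev--Volkov field on $A$ is obtained by sampling $c$ from $\mu_A$ and then a centered Gaussian function with covariance $G=2\pi\Delta_c^{-1}$.
\end{quote}
For a patch $P$ we put $\mu_P=\mu_{P^\circ}$, and we write $\mu_P^*$ for the same measure with the colors exchanged. For a disk patch, $\mu_P^{\rm free}$ denotes the measure on the black graph of $P$ with one pinned vertex. The symbol $\preceq$ denotes stochastic domination.

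\begin{lemma}\label{lem:mono}
\begin{enumerate}[(a)]
\item The measure $\mu_{H,S}$ is stochastically increasing in $H$ and $S$.
\item Under $\mu_{H,S}$, the weights $c_e$ are dominated by independent variables with laws $\rho_{\theta_e}$, and the $1/c_e$ by independent variables with laws $\rho_{\pi-\theta_e}$.
\item If $c$ has law $\mu_P^{\rm free}$, then $1/c$ has law $\mu_P^*$.
\item Let $c$ have law $\mu_A$. On every patch $P$ we have $1/c\preceq\mu_P^*$. If $P^\circ\subset A$, then also $c\preceq\mu_P$ on $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a measure $\rho$ and $r\in[0,\infty]$, let $\rho^r$ be the probability measure proportional to $(1+rc)^{-1/2}\rho(dc)$, read as $c^{-1/2}\rho(dc)$ if $r=\infty$. It is stochastically decreasing in $r$. Given the other weights, $c_e$ has law $\rho_{\theta_e}^r$, where $r$ is the effective resistance across $e$ in $H\setminus e$ with $S$ identified to a point. This resistance decreases when the other weights, $H$ or $S$ increase. Holley's coupling of heat-bath dynamics gives (a) and (b).

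By the matrix-tree theorem and planar duality of spanning trees, the free black determinant is $\prod_e c_e$ times the white determinant for the weights $1/c$ with the boundary pinned. So Lemma \ref{lem:mix}(a) gives (c). For (d), take a large disk patch $P'$. Then $\mu_A\succeq\mu_{P'}^{\rm free}$, so $1/c\preceq\mu_{P'}^*\preceq\mu_P^*$. The last claim is a case of (a).
\end{proof}

In particular $c_e$ and $1/c_e$ have uniformly bounded exponential moments of some positive order. By (a), the measures $\mu_A$ decrease to a limit $\mu$ as $A\uparrow F$.

\begin{lemma}\label{lem:angle}
Suppose that the angles $\theta_e$ on $H$ are changed by at most $\eta$, staying in $[\epsilon_0,\pi-\epsilon_0]$. Then the new measure is dominated by the law of $e^{C\eta}c$ under the old one.
\end{lemma}
\begin{proof}
Write $\rho\trianglelefteq\tilde\rho$ if $\rho^r\preceq\tilde\rho^r$ for all $r$. Let $\Lambda\rho$ be the image of $\rho$ under $c\mapsto\Lambda c$. Since $\det\Delta_c$ is homogeneous, Holley's coupling reduces the claim to $\rho_{\theta'}\trianglelefteq\Lambda\rho_\theta$ for $\Lambda\ge e^{C|\theta-\theta'|}$.

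If $\theta,\theta'\le\pi/2$, Lemma \ref{lem:mix}(c) gives $k_{\theta'}(t)\le k_\theta(t/\Lambda)$. So $\Lambda\rho_\theta$ is the law of $c+y$, where $c$ has law $\rho_{\theta'}$ and $y\ge0$ is independent. For fixed $y$, the factor $(1+r(c+y))^{-1/2}$ is proportional to $(1+r'c)^{-1/2}$ with $r'\le r$. This proves the claim. The operation in Lemma \ref{lem:mix}(a) reverses $\trianglelefteq$, which gives the case $\theta,\theta'\ge\pi/2$. The remaining case follows by passing through $\pi/2$.
\end{proof}

\subsection{A Poincar\'e inequality}

\begin{proposition}\label{prop:poincare}
Let $p,q$ be non-zero polynomials in finitely many weights $c_e$, with non-negative coefficients and of degree at most one in each variable. Let $\tau\in[0,1]$. Under the probability measure proportional to $p^{-(1-\tau)/2}q^{-\tau/2}\prod_e\rho_{\theta_e}(dc_e)$, we have for $m\ge2$
\[
\|f-\EE f\|_m\le C_m\Big\|\Big(\sum_e(c_e+c_e^3)(\partial_{c_e}f)^2\Big)^{1/2}\Big\|_m .
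\]
Here $f$ is any smooth function such that $f$ and $\nabla f$ are bounded by polynomials in $c$ and $1/c$. The constant does not depend on $p$, $q$, $\tau$ or the number of variables.
\end{proposition}
\begin{proof}
Put $y_e=c_e$ if $\theta_e\le\pi/2$, and $y_e=1/c_e$ otherwise. By Lemma \ref{lem:mix}(a), the law of $y$ has the same form, with all angles at most $\pi/2$. Since $y_e(\partial_{y_e}f)^2\le(c_e+c_e^3)(\partial_{c_e}f)^2$, the case $m=2$ reduces to
\begin{equation}\label{eq:PI}
\Var f\le\lambda^{-1}\,\EE\sum_ey_e(\partial_{y_e}f)^2 .
\end{equation}

Fix $\theta\le\pi/2$. By Lemma \ref{lem:mix}(c), the function $\kappa(y)=e^{\lambda y}k_\theta(y)$ decreases from $\infty$ to $0$, exponentially fast at infinity. For $1\le j\le n^2$ define $l_j$ by $\kappa(l_j)=j/n$. Let $Y_j$ be independent with densities proportional to $y^{1/n-1}$ on $(0,l_j)$. Then
\[
1-\EE e^{-sY_j}=\frac1n\int_0^{l_j}(1-e^{-sy})(y/l_j)^{1/n}\frac{dy}y .
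\]
These numbers tend to $0$ uniformly in $j$, because $l_1=O(\log n)$. Their sum tends to $\int(1-e^{-sy})\kappa(y)\,dy/y$ by dominated convergence. So $\sum_jY_j$ converges to the law with L\'evy measure $\kappa(y)\,dy/y$. If we multiply each density by $e^{-\lambda y}$ and renormalize, the sum converges to $\rho_\theta$.

Replace every $y_e$ by such a sum $\sum_je^{t_{e,j}}$, and replace $p,q$ by $p+\epsilon,q+\epsilon$. The variables $t_{e,j}$ range over a product of half-lines, with density proportional to $e^{-U}$, where
\[
U=\sum_{e,j}\big(\lambda e^{t_{e,j}}-t_{e,j}/n\big)+\tfrac{1-\tau}2\log(p+\epsilon)+\tfrac\tau2\log(q+\epsilon).
\]
The last two terms are convex in $t$, being logarithms of positive sums of exponentials of linear forms. Thus $\operatorname{Hess}U\ge\operatorname{diag}(\lambda e^{t_{e,j}})$. The Brascamp--Lieb inequality \cite{BL} gives
\[
\Var f\le\EE\sum_{e,j}\frac{(e^{t_{e,j}}\partial_{y_e}f)^2}{\lambda e^{t_{e,j}}},
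\]
which is \eqref{eq:PI} for the approximating measure. For compactly supported $f$, let $n\to\infty$ and then $\epsilon\to0$. General $f$ are handled by cutoffs, since the proof of Lemma \ref{lem:mono}(b) applies to the present measures. For $m>2$, apply the case $m=2$ to $|f-\EE f|^{m/2}$, use H\"older's inequality, and iterate.
\end{proof}

\begin{corollary}\label{cor:pin}
If $H$ has $N\ge2$ edges and $S\subset S'$, then
\[
\sum_e\big(\EE_{H,S'}c_e-\EE_{H,S}c_e\big)\le C\sqrt{N\,|S'\setminus S|\log N}.
\]
\end{corollary}
\begin{proof}
Apply Proposition \ref{prop:poincare} with $p,q$ the two determinants. The derivative of $\EE\sum c_e$ in $\tau$ is $\frac12\Cov(\sum c_e,\log(p/q))$, and $\Var\sum c_e\le CN$. The derivative $r_e=\partial_{c_e}\log(p/q)$ is a difference of effective resistances, so $0\le r_e\le1/c_e$. By homogeneity, $\sum c_er_e=|S'\setminus S|$. Hence
\[
\Var\log(p/q)\le C|S'\setminus S|\;\EE\max_e(c_e+1/c_e)\le C|S'\setminus S|\log N.\qedhere
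\]
\end{proof}

\section{Regularity of discrete harmonic functions}\label{sec:reg}

Call a finite set $A\subset F$ \emph{simple} if every component of $F\setminus A$ in the black graph is infinite. The sets $A_\delta$ are simple, because $\mathbb C\setminus D$ is connected and unbounded. Throughout, $G=2\pi\Delta_c^{-1}$ is the Green function of a simple set $A$, extended by zero, and $G_x=G(x,\cdot)$. In all statements about $G$, the weights may have law $\mu_{A'}$ for any $A'\supset A$, or the limit law $\mu$. All constants are uniform in these choices.

Let $R$ be larger than a constant $R_0$, and put $s=\log^2R$. Partition the rhombi into blocks of size $s$ along a square grid. Let $\GG(z,R)$ be the event that every such block meeting the disk $B(z,10R)$ satisfies
\[
\max(c_e+1/c_e)\le s,\qquad \sum(c_e+1/c_e)\le\Lambda s^2 .
\]
For a large constant $\Lambda$, Lemma \ref{lem:mono}(b) gives $\mathbb P(\GG(z,R)^c)\le C_mR^{-m}$ for all $m$. Consequently the complement of $\GG(z,R)$ contributes a negligible amount to the moments of any quantity bounded by a fixed polynomial in $R$, $c$ and $1/c$ on $B(z,10R)$. We use this without further comment.

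\begin{lemma}\label{lem:meyers}
There are $\beta\in(0,1)$ and $0<\alpha<\beta/(2+\beta)$ with the following property. Let $B$ be a disk of radius between $R/100$ and $R$, with $2B\subset B(z,10R)$. Let $u$ be harmonic on $A\cap2B$ and zero on $2B\setminus A$. On $\GG(z,R)$,
\begin{gather}
\sum_{e\text{ meets }B}|du_e|^{2+\beta}\le(\log R)^CR^{-\beta}(\osc_{2B}u)^{2+\beta},\label{eq:meyers}\\
|u_x-u_y|\le C\Big(\frac{|x-y|+s}R\Big)^\alpha\osc_{2B}u\qquad(x,y\in B).\label{eq:holder}
\end{gather}
\end{lemma}
\begin{proof}
On the grid square of a block $P$, let $g$ be the constant $s^{-1}\En_{c,P}(u)^{1/2}$. Consider concentric disks $B_r\subset B_{4r}\subset\frac95B$ with $r\ge Cs$.

From any $x\in B_{2r}$ there is a path leaving $B_{3r}$ on which $u\ge u_x$. Otherwise the component of $x$ in $\{u\ge u_x\}$ would lie in $A$, since $A$ is simple, and this would contradict the maximum principle. The same holds for $u\le u_x$. So \eqref{eq:cross} and the Cauchy--Schwarz inequality in each block give
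\begin{equation}\label{eq:osc}
\osc_{B_{2r}}u\le Cr\avg_{B_{4r}}g .
\end{equation}
Next let $w=u-m$, where $m$ is a value of $u$ in $B_{2r}$, chosen to be $0$ if $B_{2r}$ contains a vertex outside $A$. For a cutoff $\chi$ supported well inside $B_{2r}$, summation by parts gives
\[
\En_c(\chi w)=\sum_{e=xy}c_e(d\chi_e)^2w_xw_y .
\]
Hence $\avg_{B_r}g^2\le Cr^{-2}(\osc_{B_{2r}}u)^2$. Together with \eqref{eq:osc}, this yields
\[
(\avg_{B_r}g^2)^{1/2}\le C\avg_{B_{4r}}g .
\]
This inequality also holds for $r\le Cs$, because $g$ is constant on grid squares. Gehring's lemma \cite[Chapter V]{Giaquinta} gives $\beta>0$ such that
\[
(\avg_{\frac65B}g^{2+\beta})^{1/(2+\beta)}\le C(\avg_{\frac95B}g^2)^{1/2}\le CR^{-1}\osc_{2B}u .
\]
The last step uses the cutoff identity again. Now \eqref{eq:meyers} follows from $|du_e|\le s^{3/2}g$. Finally, \eqref{eq:holder} follows from \eqref{eq:osc} and H\"older's inequality.
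\end{proof}

\begin{proposition}\label{prop:green}
Let $x,y\in A$, $m\ge1$ and $r\ge0$. Put
\[
\Gamma_x(r)=\sum_{\dist(e,x)\ge r}(c_e+c_e^3)(dG_x)_e^4,\qquad \Xi(x,y)=\sum_e(c_e+c_e^3)(dG_x)_e^2(dG_y)_e^2 .
\]
\begin{enumerate}[(a)]
\item On $\GG(x,R)$, the oscillation of $G_x$ on $\{R/4\le|z-x|\le4R\}$ is at most $C$.
\item The sum of $|dG_x|^{2+\beta}$ over $\{e:R\le\dist(e,x)\le2R\}$ has $L^m$ norm at most $C_m(\log R)^CR^{-\beta}$. Moreover $\|\Gamma_x(r)\|_m\le C_m(1+r)^{-4\alpha}$.
\item We have $\|\Xi(x,y)\|_m\le C_m(1+|x-y|)^{-2\alpha}$ and
\[
\|G(x,y)-\EE G(x,y)\|_m\le C_m(1+|x-y|)^{-\alpha}.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
The current $c\,dG_x$ has total strength $2\pi$, so $|dG_x|\le2\pi/c$.

For (a), take $p,q$ in the annulus with $|p-q|\le R/100$ and $G_x(p)>G_x(q)$. Let $w$ be $G_x$ truncated to the interval $[G_x(q),G_x(p)]$, and let $t$ be the length of this interval. Then $\En_c(w)\le\sum c\,dw\,dG_x\le2\pi t$. By the maximum principle, $w$ is maximal on a path from $p$ to $x$, and minimal on a path from $q$ to infinity. Apply \eqref{eq:cross} to the annulus about $p$ with radii $R/20$ and $R/10$. It gives $t\le C\En_c(w)^{1/2}\le C\sqrt t$, so $t\le C$. A bounded number of such steps proves (a).

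The first claim in (b) follows from (a) and \eqref{eq:meyers}, by covering the annulus with boundedly many disks. Since the $\ell^4$ norm is at most the $\ell^{2+\beta}$ norm, this annulus contributes at most $C_m(\log R)^CR^{-4\beta/(2+\beta)}$ to $\|\Gamma_x\|_m$. Sum over dyadic $R$. The boundedly many rhombi near $x$ are handled by $|dG_x|\le2\pi/c$.

For (c), put $r=|x-y|/3-2$, or $r=0$ if this is negative. Every rhombus is at distance at least $r$ from $x$ or from $y$. Hence $\Xi\le(\Gamma_x(r)\Gamma_y(0))^{1/2}+(\Gamma_x(0)\Gamma_y(r))^{1/2}$. Since $\partial_{c_e}G(x,y)=-(dG_x)_e(dG_y)_e/2\pi$, Proposition \ref{prop:poincare} gives the last claim.
\end{proof}

\section{Effective conductivity}\label{sec:cond}

Let $P$ be a patch and $f$ a function on the black vertices. Let $u^f$ be the function that equals $f$ on $\partial P$ and is harmonic on $P^\circ$. It minimizes $\En_{c,P}$ for these boundary values. Define the quadratic form
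\[
\nu_P(f)=\EE_{\mu_P}\,\En_{c,P}(u^f),
\]
and define $\nu_P^*$ in the same way with the colors exchanged. The goal of this section is the following estimate.

\begin{theorem}\label{thm:cell}
For every $\epsilon>0$ there is $L_0$ such that every block $P$ of size $L\ge L_0$, in every rhombic tiling, satisfies
\[
\nu_P(\ell_\xi),\ \nu_P^*(\ell_\xi)\le(1+\epsilon)|\xi|^2L^2\qquad\text{for all }\xi .
\]
\end{theorem}

We record three tools. First, let $P_k$ be disjoint subpatches of $P$. Take the function equal to the minimizer in each $P_k$, and to $f$ elsewhere. The minimal energy increases with $c$. So by Lemma \ref{lem:mono}(d), its expected energy under $\mu_P$ is at most the right side of
\begin{equation}\label{eq:glue}
\nu_P(f)\le\sum_k\nu_{P_k}(f)+C\sum_{e\in P\setminus\bigcup P_k}(df_e)^2 .
\end{equation}
Second, \eqref{eq:defect} and Lemma \ref{lem:mono}(d) give
\begin{equation}\label{eq:lower}
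\nu_P(f)+\nu_P^*(g)\ge2[f,g]_P .
\end{equation}
The third tool is the star--triangle relation.

\begin{lemma}\label{lem:flip}
A flip inside $P$ does not change $\nu_P(f)$. It does not change $\EE_{\mu_P}u^f_x$ either, if $x\in P^\circ$ is not the center of the flipped hexagon.
\end{lemma}
\begin{proof}
Consider the Faddeev--Volkov field on $P^\circ$ with boundary values $tf$. By \eqref{eq:star}, a flip multiplies its partition function $\mathcal Z(t)$ by a constant independent of $t$, and preserves the law of $h_x$. Integrating out the Gaussian field gives
\[
\frac{\mathcal Z(t)}{\mathcal Z(0)}=\EE_{\mu_P}e^{-t^2\En_{c,P}(u^f)/4\pi},\qquad
\frac{\mathcal Z(t)}{\mathcal Z(0)}\,\EE h_x=t\,\EE_{\mu_P}\big[u^f_xe^{-t^2\En_{c,P}(u^f)/4\pi}\big].
\]
Compare the terms of order $t^2$ in the first formula and of order $t$ in the second.
\end{proof}

\subsection{Periodic tilings}

Consider the tiling by translates of one rhombus, with sides $e_1,e_2$ at an angle $\vartheta\in(0,\pi)$. For $n$ a power of two, let $P_n$ be the rhombus of side $n$ centered at a black vertex. Translation by $e_1$ exchanges the colors, so every bound on $\nu$ gives a bound on $\nu^*$.

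\begin{proposition}\label{prop:lattice}
There is a positive definite symmetric matrix $\sa_\vartheta$, with determinant $1$ and eigenvectors $e_1\pm e_2$, such that
\[
\limsup_{n\to\infty}\nu_{P_n}(\ell_\xi)/|P_n|\le\xi\cdot\sa_\vartheta\xi .
\]
\end{proposition}
\begin{proof}
The measures $\mu_{P_n}$ decrease to $\mu$, and the measures $\mu_{P_n}^{\rm free}$ increase to a limit $\mu^{\rm free}\preceq\mu$. Both limits are invariant under the symmetries of the colored tiling. On $P_n$ they lie between $\mu_{P_n}^{\rm free}$ and $\mu_{P_n}$. Corollary \ref{cor:pin} shows that the total difference of the mean weights in $P_n$ is $o(n^2)$. So the two limits have the same mean weights, and $\mu^{\rm free}=\mu$.

The conditional law in $P_n$, given the weights outside, also lies between $\mu_{P_n}^{\rm free}$ and $\mu_{P_n}$. Hence $\mu$ is mixing. By Lemma \ref{lem:mono}(c), the law of $1/c$ is the translate of $\mu$ by $e_1$.

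Let $\xi\cdot\sa\xi$ be the decreasing limit of $\EE_\mu\En_{c,P_n}(u^{\ell_\xi})/|P_n|$. By reflection symmetry, $e_1\pm e_2$ are eigenvectors of $\sa$. Cut $P_n$ into copies of a fixed $P_m$. On the copies far from $\partial P_n$, the measure $\mu_{P_n}$ is close to $\mu$ by monotonicity. Gluing minimizers shows that the $\limsup$ in the statement is at most $\xi\cdot\sa\xi$. By \eqref{eq:defect} and \eqref{eq:stokes}, $\xi\cdot\sa\xi+\zeta\cdot\sa\zeta\ge2\,\xi\wedge\zeta$ for all $\xi,\zeta$. Hence $\det\sa\ge1$. It remains to prove the opposite inequality.

Let $u$ be a random function with $u_0=0$ whose increments are jointly stationary with $c$, have finite mean energy, and satisfy $\EE\,du=d\ell_\xi$. We claim that
\begin{equation}\label{eq:stat}
\xi\cdot\sa\xi\le\text{the mean energy of $u$ per unit area},
\end{equation}
provided that $du$ is a function of $c$. Indeed, the mean ergodic theorem in two directions gives $\EE|u_x-\ell_\xi(x)|=o(|x|)$. Let $T=\dist(\cdot,\partial P_n)$, and let $\hat u=\med(u,\ell_\xi-T,\ell_\xi+T)$ be the median. It equals $\ell_\xi$ on $\partial P_n$, and $|d\hat u|\le\max(|du|,C|\xi|)$. The expected number of vertices of $P_n$ where $\hat u\ne u$ is $o(n^2)$. So the expected energy of $\hat u$ exceeds that of $u$ by at most $o(n^2)$, which proves \eqref{eq:stat}.

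Take the closure, in the norm of mean energy, of the differentials of bounded stationary functions of $c$. Let $du^\xi$ be the element of least norm in $d\ell_\xi$ plus this space. Write its mean energy per unit area as $\xi\cdot\tilde\sa\xi$. Then $\sa\le\tilde\sa$ by \eqref{eq:stat}. By minimality, $c\,du^\xi$ has zero divergence, so it equals $dv$ for a function $v$ on the white vertices. The energy of $v$ for the weights $1/c$ equals that of $u^\xi$.

Write $\EE\,dv=d\ell_\zeta$. Orthogonality gives $\EE\sum d\ell_{\xi'}\,dv=\EE\sum c\,du^{\xi'}du^\xi$, with the sums taken over a fundamental domain. That is, $\xi'\wedge\zeta=\xi'\cdot\tilde\sa\xi$ for all $\xi'$, so $\zeta=(\tilde\sa\xi)^\perp$. By self-duality we can apply \eqref{eq:stat} to $v$. This gives $\zeta\cdot\sa\zeta\le\xi\cdot\tilde\sa\xi$, which means $\sa\le\tilde\sa/\det\tilde\sa$. Therefore $\det\sa\le\min(\det\tilde\sa,1/\det\tilde\sa)\le1$.
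\end{proof}

\begin{proposition}\label{prop:iso}
The matrix $\sa_\vartheta$ is the identity for every $\vartheta$.
\end{proposition}
\begin{proof}
There is a linear map, diagonal in the basis $e_1\pm e_2$, that turns $\int\nabla\Phi\cdot\sa_\vartheta\nabla\Phi$ into the ordinary Dirichlet integral. After scaling, it sends our rhombus to a unit rhombus with some angle $f(\vartheta)\in(0,\pi)$. Clearly $f(\pi-\vartheta)=\pi-f(\vartheta)$. We must show that $f(\vartheta)=\vartheta$.

Let $X$ be the hexagon spanned by three unit vectors at consecutive angles $\vartheta,\vartheta'$, where $\vartheta+\vartheta'<\pi$. It has two tilings by three rhombi. Applying $f$ to the angles in each tiling defines two piecewise flat metrics on $X$, with Dirichlet integrals $I_1$ and $I_2$. Both metrics induce Euclidean length on $\partial X$. At one corner their angles are $\omega_1=f(\vartheta+\vartheta')$ and $\omega_2=f(\vartheta)+f(\vartheta')$.

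Subdividing the three rhombi gives two tilings of $nX$. By (T1) and Lemma \ref{lem:flip}, they have the same form $\nu$. Let $\Phi,\Psi$ be piecewise affine on $X$, and rescale them to $n\Phi(\cdot/n)$ and $n\Psi(\cdot/n)$. Bound $\nu$ in the first tiling and $\nu^*$ in the second, using \eqref{eq:glue} and Proposition \ref{prop:lattice}. Then \eqref{eq:lower} and \eqref{eq:stokes} give, as $n\to\infty$,
\[
I_1(\Phi)+I_2(\Psi)\ge2\oint_{\partial X}\Phi\,d\Psi .
\]
By density, this holds for all Lipschitz functions.

Let $\chi$ be smooth, with compact support far out on the negative axis. In polar coordinates $(r,\varphi)$ of the first metric at the corner, take $\Phi=\chi(\log r)\varphi/\omega_1$. In those of the second metric, take $\Psi=-\omega_2^{-1}\int_{-\infty}^{\log r}\chi$. The inequality becomes
\[
\frac1{\omega_1}\int\chi^2+\frac{\omega_1}3\int\chi'^2+\frac1{\omega_2}\int\chi^2\ge\frac2{\omega_2}\int\chi^2 .
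\]
Letting $\chi$ vary slowly gives $\omega_1\le\omega_2$. Exchanging the tilings gives equality. So $f$ is positive and additive, hence linear. Since $f(\pi/2)=\pi/2$, it is the identity.
\end{proof}

\subsection{Tilings with finitely many directions}

In this subsection all sides have directions in $\frac\pi K\mathbb Z$, and constants may depend on $K$. A tiling of a polygon is \emph{coarse} if it consists of at most $4K^2$ parallelograms, each tiled by translates of one rhombus.

\begin{lemma}\label{lem:zonogon}
Let $B$ be a disk of radius $R\ge1$. The rhombi meeting $B$ extend to a tiling of a convex polygon $Z$ of diameter at most $CR$, with directions in $\frac\pi K\mathbb Z$. For each vertex $x$, this tiling can be made coarse by flips, none of which is centered at $x$.
\end{lemma}
\begin{proof}
Fill the holes in the union of the rhombi meeting $B$. This gives a disk patch with $O(R)$ boundary sides. Complete it to a convex polygon by (T2). Then remove each track that contains no rhombus of the patch, translating the two sides together. The polygon stays convex and the patch stays intact. Every remaining track contains a boundary side of the patch. So there are $O(R)$ tracks, and their directions occur in the patch.

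Rotate so that no side is horizontal. There is an upward path $\pi$ from the lowest to the highest vertex of $Z$ through $x$. Exchanging two consecutive non-parallel steps of an upward path sweeps out a rhombus. Sorting the steps by increasing angle moves the path to the right and ends at the right boundary of $Z$. Sorting by decreasing angle ends at the left boundary.

Let $\pi_0$ be obtained from $\pi$ by sorting the steps before $x$ and those after $x$ separately, by increasing angle. It passes through $x$. Continuing the sorting shows that the region to the right of $\pi$ has a tiling containing $\pi_0$. By (T1), we reach this tiling by flips that leave $\pi$ in place. The path $\pi_0$ consists of at most $2K$ straight segments. Sorting whole segments tiles both sides of $\pi_0$ by parallelograms, at most one for each pair of segments. By (T1) again, we reach this coarse tiling by flips that leave $\pi_0$ in place.
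\end{proof}

Any tiling of $Z$ extends to the plane with the same directions, by repeatedly adding tracks along the boundary. The set $Z^\circ$ is then simple, so Section \ref{sec:reg} applies to it.

\begin{proposition}\label{prop:finite}
For blocks $P$ of size $L$ and $|\xi|=1$, we have $\nu_P(\ell_\xi)\le L^2+o(L^2)$ as $L\to\infty$. The error is uniform over all tilings with directions in $\frac\pi K\mathbb Z$.
\end{proposition}
\begin{proof}
Center the block at $0$, and take $Z$ from Lemma \ref{lem:zonogon} for the disk $B(0,20L)$. Put $\ell=\ell_\xi$ and $\ell'=\ell_{\xi^\perp}$. Let $c$ have law $\mu_Z$, and let $u$ be the harmonic extension of $\ell$ from $\partial Z$. Then $|u|\le CL$.

\emph{Step 1: the energy and the mean of $u$.} Fix a black vertex $x\in B(0,3L)$, and pass to the coarse tiling given by Lemma \ref{lem:zonogon}. Given $\epsilon>0$, fill its parallelograms with copies of a large fixed $P_n$, leaving out $O(L)$ rhombi. By Propositions \ref{prop:lattice} and \ref{prop:iso}, the glued function $\tilde u$ in \eqref{eq:glue} satisfies
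\[
|\tilde u-\ell|\le Cn,\qquad \EE\En_{c,Z}(\tilde u)\le(1+\epsilon)|Z|+O(L).
\]
The same holds for the white vertices and $\ell'$. Since $[\ell,\ell']_Z=|Z|+O(L)$, inequality \eqref{eq:lower} yields
\begin{equation}\label{eq:energyZ}
\nu_Z(\ell)=|Z|+o(L^2),\qquad\nu_Z^*(\ell')=|Z|+o(L^2).
\end{equation}
By orthogonality, $\EE\En_{c,Z}(u-\tilde u)\le\epsilon|Z|+o(L^2)$. The function $w=u-\tilde u$ vanishes on $\partial Z$, and summing along horizontal lines gives $\sum|w|\le CL\sum|dw|$. By the Cauchy--Schwarz inequality, and since $\epsilon$ is arbitrary, $\EE\sum_{Z^\circ}|u-\ell|=o(L^3)$. Then \eqref{eq:holder} gives $\EE u_x=\ell(x)+o(L)$. By Lemma \ref{lem:flip}, this estimate and \eqref{eq:energyZ} also hold in the original tiling of $Z$, to which we now return.

\emph{Step 2: the variance of $u$.} We have $\partial_{c_e}u_x=-du_e(dG_x)_e/2\pi$, where $G$ is the Green function of $Z^\circ$. So
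\[
\Var u_x\le C\,\EE\sum_e(c_e+c_e^3)(du_e)^2(dG_x)_e^2 .
\]
By Cauchy--Schwarz and \eqref{eq:meyers}, the rhombi meeting $B(0,4L)$ contribute at most $(\log L)^CL^{4/(2+\beta)}\Gamma_x(0)^{1/2}$ on $\GG(0,4L)$. The others contribute at most
\[
\max_{e\in Z}(c_e+1/c_e)^{1/2}\,\En_{c,Z}(u)\,\Gamma_x(L)^{1/2},\qquad\text{where }\En_{c,Z}(u)\le C\sum_{e\in Z}c_e .
\]
Proposition \ref{prop:green}(b) gives $\Var u_x=o(L^2)$. With Step 1 and \eqref{eq:holder}, we obtain
\begin{equation}\label{eq:close}
L^{-1}\max_{B(0,2L)}|u-\ell|\to0\quad\text{in probability}.
\end{equation}
Let $c^*$ have law $\mu_Z^*$, coupled so that $1/c\le c^*$. The harmonic extension $v$ of $\ell'$ for the weights $c^*$ satisfies the analogue of \eqref{eq:close}.

\emph{Step 3: restriction to $P$.} Fix $\epsilon>0$ and put $T=(\epsilon L-\dist(\cdot,\partial P))_+$. Define
\[
\hat u=\med(\ell,u-T,u+T),\qquad\hat v=\med(\ell',v-T,v+T).
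\]
Then $\hat u=u$ outside a layer of $O(\epsilon L^2)$ rhombi, and $|d\hat u|\le|du|+C$. The same holds for $\hat v$. So the expected energies increase by $O(\sqrt\epsilon L^2)$. By \eqref{eq:defect} and \eqref{eq:energyZ}, the quantity
\[
\mathcal D=\sum_{e\in Z}(c_e^{1/2}d\hat u_e-c_e^{-1/2}d\hat v_e)^2
\]
has expectation $O(\sqrt\epsilon L^2)+o(L^2)$. By \eqref{eq:close}, with probability tending to one we have $\hat u=\ell$ and $\hat v=\ell'$ on $\partial P$. On this event,
\begin{equation}\label{eq:onP}
\En_{c,P}(\hat u)\le[\hat u,\hat v]_P+\big(\mathcal D\,\En_{c,P}(\hat u)\big)^{1/2}=L^2+O(L)+\big(\mathcal D\,\En_{c,P}(\hat u)\big)^{1/2}.
\end{equation}
The last term has expectation $O(\epsilon^{1/4}L^2)+o(L^2)$.

\emph{Step 4: change of boundary conditions.} Pin in addition the $O(L)$ black vertices of $\partial P$. This gives weights $c'\ge c$ whose restriction to $P$ has law $\mu_P$. By Corollary \ref{cor:pin}, $\EE\sum(c'_e-c_e)\le CL^{3/2}\log L$. Put $q=(2+\beta)/\beta$. With probability tending to one, \eqref{eq:meyers} and H\"older's inequality give
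\begin{align*}
\sum_{P}(c'-c)(d\hat u)^2&\le\Big(\sum_P|d\hat u|^{2+\beta}\Big)^{1-1/q}\Big(\max_Pc'^{\,q-1}\sum_P(c'-c)\Big)^{1/q}\\
&\le(\log L)^CL^{2-1/2q}.
\end{align*}
So \eqref{eq:onP} bounds the minimal energy for $c'$ in $P$, up to $o(L^2)$, outside an event of probability $o(1)$. On that event we use the bound $C\sum_Pc'_e$, whose $L^2$ norm is $O(L^2)$. Thus $\nu_P(\ell)\le L^2+C\epsilon^{1/4}L^2+o(L^2)$, and $\epsilon$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cell}]
Take $K$ large, and round the direction of every side to the nearest multiple of $\pi/K$. Parallel sides stay parallel. This defines a piecewise affine map $z\mapsto\tilde z$ such that $\tilde z-z$ is $O(1/K)$-Lipschitz. It is therefore a homeomorphism onto a new rhombic tiling, with angles in $[\epsilon_0/2,\pi-\epsilon_0/2]$. Let $\tilde P$ be the image of $P$, and let $|\xi|=1$. Since $\nu_P^{1/2}$ is a seminorm, Lemma \ref{lem:angle} gives
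\[
\nu_P(\ell_\xi)^{1/2}\le e^{C/K}\nu_{\tilde P}(\ell_\xi)^{1/2}+CL/K,
\]
where $C$ does not depend on $K$. The patch $\tilde P$ has area $(1+O(1/K))L^2+O(L)$ and perimeter $O(L)$. Filling it with blocks of a large fixed size, \eqref{eq:glue} and Proposition \ref{prop:finite} give $\nu_{\tilde P}(\ell_\xi)\le|\tilde P|+o(L^2)$. Let $L\to\infty$ and then $K\to\infty$. Exchanging the colors gives the bound on $\nu^*$.
\end{proof}

\section{Convergence to the Gaussian free field}\label{sec:GFF}

A \emph{flow} $I$ is an antisymmetric function on oriented black diagonals. If $w$ vanishes off $A$, then summation by parts gives
\begin{equation}\label{eq:thomson}
\Big(\sum_xw_x\dv I(x)\Big)^2\le\En_c(w)\sum_{e\text{ has a corner in }A}I_e^2/c_e .
\end{equation}
Fix $\epsilon>0$, and partition the rhombi into blocks $P$ of size $L_0(\epsilon)$, with squares $\square_P$.

\begin{lemma}\label{lem:recovery}
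\begin{enumerate}[(a)]
\item For a smooth vector field $J$, there is a random flow $I$ with $\dv I(x)=\int_{C_x}\dv J$ such that for every block
\[
\EE\sum_{e\in P}I_e^2/c_e\le(1+C\epsilon)\int_{\square_P}|J|^2+C_\epsilon\sup_{2\square_P}|\nabla J|^2 .
\]
\item Let $\Phi$ be smooth, and suppose that every block meeting its support has all its black vertices in $A$. There is a random function $u$ vanishing off $A$, with $|u-\Phi|\le C_\epsilon\|\nabla\Phi\|_\infty$, such that for every block
\[
\EE\En_{c,P}(u)\le(1+C\epsilon)\int_{\square_P}|\nabla\Phi|^2+C_\epsilon\sup_{2\square_P}|\nabla^2\Phi|^2 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The fluxes of $J$ across the white diagonals form a flow with the stated divergence. On $P$, this flow is $d\ell_\xi+O_\epsilon(\sup|\nabla J|)$, where $\xi$ is the value of $J^\perp$ at the center of $\square_P$. Let $v$ be the white harmonic extension of $\ell_\xi$ in $P$ for the weights $1/c$. Add $d(v-\ell_\xi)$ to the flow on $P$. This does not change the divergence, because $v-\ell_\xi$ vanishes on $\partial P$. Now (a) follows from Lemma \ref{lem:mono}(d), Theorem \ref{thm:cell}, and the inequality $(p+q)^2\le(1+\epsilon)p^2+(1+1/\epsilon)q^2$. For (b), add $u^{\ell_\xi}-\ell_\xi$ to $\Phi$ in each block meeting the support, where $\xi$ is the value of $\nabla\Phi$ at the center.
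\end{proof}

\begin{proposition}\label{prop:logbound}
If $A\subset B(x,N)$, then for every $\epsilon>0$ and every $y$,
\[
\EE G(x,y)\le(1+\epsilon)\log_+\frac N{1+|x-y|}+C_\epsilon .
\]
\end{proposition}
\begin{proof}
Let $r=|x-y|$, and suppose first that $R_0\le r\le N$. Take
\[
J=\chi(|z-x|/r)\,\frac{z-x}{2\pi|z-x|^2},
\]
where $\chi$ increases smoothly from $0$ to $1$ on $[1,2]$. The divergence of the flow in Lemma \ref{lem:recovery}(a) is a probability measure on the vertices near $\{r\le|z-x|\le2r\}$. Let $m$ be the minimum of $G_x$ on these vertices. The function $w=\min(G_x,m)$ has energy at most $2\pi m$, so \eqref{eq:thomson} gives $m\le2\pi\sum I_e^2/c_e$. Hence $\EE m\le(1+C\epsilon)\log(N/r)+C_\epsilon$. Proposition \ref{prop:green}(a) gives $\EE G(x,y)\le\EE m+C$. For $r<R_0$, compare with a vertex at distance about $R_0$, using $|dG_x|\le2\pi/c$.
\end{proof}

We now return to tilings of side $\delta$. Let $G_\delta$ be the Green function of $A_\delta$, extended to be constant on products of faces.

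\begin{proposition}\label{prop:Gconv}
We have $G_\delta\to G_D$ in probability, both in $L^1(D\times D)$ and locally uniformly off the diagonal.
\end{proposition}
\begin{proof}
Let $f\in C_c^\infty(D)$ and $f_x=\int_{C_x}f$. Then
\[
q_\delta:=\frac1{2\pi}\iint fG_\delta f=\sup_u\Big(2\sum_xf_xu_x-\En_c(u)\Big),
\]
where $u$ vanishes off $A_\delta$. After rescaling, the error terms in Lemma \ref{lem:recovery} have total size $O_\epsilon(\delta^2)$. Part (b) gives
\[
\liminf\EE q_\delta\ge\sup_{\Phi\in C_c^\infty(D)}\Big(2\int f\Phi-\int|\nabla\Phi|^2\Big)=\frac1{2\pi}\iint fG_Df .
\]
For the upper bound, take a smooth domain $D'\supset\overline D$. Let $J=\nabla U$, where $\Delta U=f$ in $D'$ and $U=0$ on $\partial D'$. Part (a) and \eqref{eq:thomson} give
\[
\limsup\EE q_\delta\le\int_{D'}|J|^2=\frac1{2\pi}\iint fG_{D'}f .
\]
As $D$ is a Jordan domain, we can let $D'$ decrease to it with $G_{D'}\to G_D$. By polarization, $\EE G_\delta\to G_D$ as distributions.

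Proposition \ref{prop:green}(a) and \eqref{eq:holder} show that $G_\delta$ and $\EE G_\delta$ are asymptotically equicontinuous off the diagonal, the former with probability tending to one. Together with Proposition \ref{prop:logbound}, this makes the convergence of $\EE G_\delta$ locally uniform there. By Proposition \ref{prop:green}(c), $G_\delta-\EE G_\delta\to0$ in $L^2(\mathbb P)$ at each point off the diagonal. This proves locally uniform convergence in probability. Dominated convergence, with Proposition \ref{prop:logbound}, gives $\EE\iint|G_\delta-G_D|\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GFF}]
For a bounded function $f$, Proposition \ref{prop:Gconv} gives
\[
\EE e^{\mathbf i\int fh_\delta}=\EE e^{-\frac12\iint fG_\delta f}\to e^{-\frac12\iint fG_Df}.
\]
By Proposition \ref{prop:logbound}, $\EE\|h_\delta\|_{H^{-s}}^2$ is bounded for each $s>0$. Since all the fields are supported in $\overline D$, they are tight in each of these spaces.
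\end{proof}

\section{Convergence to Liouville quantum gravity}\label{sec:LQG}

\subsection{The Green function on the diagonal}

We work again with side $1$. For $x\in A$ and $2^k\ge R_0$, choose a black vertex $y_k$ at distance $2^k+O(1)$ from $x$. Let
\[
\mathcal H_k=\GG(x,2^k)\cap\{|G(x,y_k)-\EE G(x,y_k)|\le1\}.
\]
Proposition \ref{prop:green}(c) gives
\begin{equation}\label{eq:Hk}
\mathbb P(\mathcal H_k^c)\le C_m2^{-mk}\qquad\text{for every }m.
\end{equation}

\begin{proposition}\label{prop:exp}
For $0<\gamma<Q$, we have $\EE\exp\big(\tfrac{\gamma^2}2(G(x,x)-\EE G(x,x))\big)\le C_\gamma$.
\end{proposition}
\begin{proof}
Let $2\pi I_e$ be the signed angle that the white diagonal of $e$ subtends at $x$. This is a unit flow from $x$ to infinity, and $|I_e|\le C/(1+\dist(e,x))$. We claim that
\begin{equation}\label{eq:seiberg}
|I_e|\le\theta_e/2\pi .
\end{equation}
The pattern is Delaunay, so no white vertex lies inside the unit circle about $x$. Let $l,l'\ge1$ be the distances from $x$ to the white corners of $e$. The cosine law gives $4\sin^2(\theta_e/2)=(l-l')^2+4ll'\sin^2(\pi I_e)$, which proves \eqref{eq:seiberg}.

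Let $X_k=2\pi\sum I_e^2/c_e$, summed over the rhombi meeting $B(x,2^k)$. Fix $\gamma'\in(\gamma,Q)$. By \eqref{eq:seiberg} and Lemmas \ref{lem:mix}(b) and \ref{lem:mono}(b),
\[
\EE e^{\gamma'^2X_k/2}\le\prod_e\int e^{\pi\gamma'^2I_e^2t}\rho_{\pi-\theta_e}(dt)\le\prod_e(1+CI_e^2)\le C2^{Ck}.
\]
By \eqref{eq:thomson}, the Green function of $A\cap B(x,2^k)$ at $(x,x)$ is at most $X_k$. On $\mathcal H_k$, the maximum principle and Proposition \ref{prop:green}(a) therefore give
\[
G(x,x)\le X_k+\EE G(x,y_k)+C\le X_k+\EE G(x,x)+C .
\]
Use this for the first $k$ at which $\mathcal H_k$ holds. By H\"older's inequality and \eqref{eq:Hk}, the expectation in the statement is at most $C_m\sum_k2^{Ck}2^{-mk(1-\gamma^2/\gamma'^2)}$. This is finite for large $m$.
\end{proof}

\subsection{A lemma on Gaussian chaos}

Fix $\gamma\in(0,2)$ and $\epsilon>0$ such that $\gamma_1^2:=(1+\epsilon)\gamma^2<4$. The next lemma concerns deterministic covariances. Its proof combines the interpolation method of Junnila and Saksman \cite{JS} with the shift property used by Shamov \cite{Shamov}.

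\begin{lemma}\label{lem:chaos}
Along a sequence $\delta\to0$, let $h_\delta$ be centered Gaussian functions on $A_\delta$. Assume that their covariances $G_\delta\ge0$ converge to $G_D$ in $L^1$ and locally uniformly off the diagonal. Let $\sigma_\delta$ be measures on $A_\delta$ that converge weakly to $\sigma$. Assume that for some $T$ and all $x$ in the support of $\sigma_\delta$,
\begin{equation}\label{eq:good}
\sigma_\delta(x)\le T|C_x|,\qquad G_\delta(x,y)\le(1+\epsilon)\log\frac1{\max(|x-y|,\delta)}+T\quad\text{for all }y\in A_\delta .
\end{equation}
Then for $0\le f\in C_c(D)$, jointly with the convergence of $h_\delta$ to $h$ against test functions,
\[
Y_\delta:=\sum_xf(x)\sigma_\delta(x)e^{\gamma h_\delta(x)-\gamma^2G_\delta(x,x)/2}\longrightarrow Y:=\int f\,\frac{d\sigma}{d^2z}\,dM_\gamma\quad\text{in law}.
\]
\end{lemma}
\begin{proof}
Fix $1<p<\min(2,4/\gamma_1^2)$. Let $h^\eta$ be an independent free field, mollified at scale $\eta>\delta$, with covariance $G^\eta\ge0$. Let $\mathfrak m_t$ be the normalized exponential of $\gamma(\sqrt t\,h_\delta+\sqrt{1-t}\,h^\eta)$ with respect to $f\sigma_\delta$, and let $|\mathfrak m_t|$ be its mass.

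We use a standard consequence of Kahane's convexity inequality and the scaling of moments \cite{Kahane,RV}. Under \eqref{eq:good}, a square $\square$ of side $l\ge\delta$ satisfies
\[
\EE\,\mathfrak m_t(\square)^p\le Cl^\zeta,\qquad\zeta=2p-\gamma_1^2p(p-1)/2>2,
\]
uniformly in $t$, $\eta$ and $\delta$. In particular $Y_\delta$ is bounded in $L^p$. Gaussian integration by parts gives
\[
\frac d{dt}\EE|\mathfrak m_t|^p=\frac{\gamma^2p(p-1)}2\,\EE\Big[|\mathfrak m_t|^{p-2}\iint(G_\delta-G^\eta)\,d\mathfrak m_t\,d\mathfrak m_t\Big].
\]
For fixed $k_0$, the pairs at distance at least $2^{-k_0}$ contribute $o(1)$ as $\delta\to0$ and then $\eta\to0$. For pairs at distance about $2^{-k}\ge\delta$ we have $G_\delta-G^\eta\le Ck$. We include the pairs at distance less than $\delta$ in the last scale. The pairs of scale $k$ are covered by $O(4^k)$ sets $\square\times\square$ of side $O(2^{-k})$, and $|\mathfrak m_t|^{p-2}\mathfrak m_t(\square)^2\le\mathfrak m_t(\square)^p$. So the close pairs contribute at most $C\sum_{k\ge k_0}k2^{-k(\zeta-2)}$, which is small for large $k_0$. The chaos of $h^\eta$ converges in $L^p$ as $\eta\to0$. Hence $\limsup\EE Y_\delta^p\le\EE Y^p$.

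Let $(h,Y')$ be a subsequential limit of $(h_\delta,Y_\delta)$. Let $\Psi$ be a bounded continuous function of finitely many test functionals. By the Cameron--Martin formula and \eqref{eq:good},
\begin{align*}
\EE[Y_\delta\Psi(h_\delta)]&=\int f(x)\,\EE\Psi(h_\delta+\gamma G_\delta(x,\cdot))\,d\sigma_\delta\\
&\to\int f(x)\,\EE\Psi(h+\gamma G_D(x,\cdot))\,d\sigma=\EE[Y\Psi(h)] .
\end{align*}
So $\EE[Y'\mid h]=Y$, while $\EE Y'^p\le\EE Y^p$ by Fatou's lemma. Strict convexity forces $Y'=Y$.
\end{proof}

\subsection{The area measure}

\begin{proof}[Proof of Theorem \ref{thm:LQG}]
Put
\[
w_x=\frac{e^{\gamma^2G_\delta(x,x)/2}}{\EE e^{\gamma^2G_\delta(x,x)/2}},\qquad\sigma_\delta=\sum_{x\in A_\delta}|C_x|w_x\delta_x .
\]
Given $c$, the measure $M_\delta$ is the normalized exponential of a Gaussian field with respect to $\sigma_\delta$. Since $\gamma<2\le Q$, Proposition \ref{prop:exp} and Jensen's inequality show that the $w_x$ are bounded in $L^q$ for some $q>1$.

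We claim that $\sigma_\delta$ converges in probability to Lebesgue measure on $D$. Let $\tilde w_x$ be a smooth truncation of $w_x$ at a fixed large level. It is a Lipschitz function of $G_\delta(x,x)$, uniformly in $x$ and $\delta$. For bounded $f$, Propositions \ref{prop:poincare} and \ref{prop:green}(c) give
\[
\Var\sum_xf(x)|C_x|\tilde w_x\le C\sum_{x,y}|C_x||C_y|\,\EE\,\Xi(x,y)\to0 .
\]
The claim follows, because $\EE w_x=1$ and the $w_x$ are uniformly integrable.

Call $x$ \emph{$T$-good} if \eqref{eq:good} holds at $x$. Suppose that $\mathcal H_k$ holds for all $k\ge k_0$, and that $G_\delta(x,x)\le\EE G_\delta(x,x)+k_0$. Then $x$ is $T$-good for some $T=T(k_0)$. Indeed, for $|x-y|\ge2^{k_0}\delta$ we use Propositions \ref{prop:green}(a) and \ref{prop:logbound}. For closer $y$ we use $G_\delta(x,y)\le G_\delta(x,x)$ and Proposition \ref{prop:logbound}. By \eqref{eq:Hk} and Proposition \ref{prop:green}(c), the probability that $x$ is not $T$-good tends to $0$ as $T\to\infty$, uniformly in $x$ and $\delta$. Let $\tau_\delta^T$ be the $\sigma_\delta$-mass of the vertices that are not $T$-good. Uniform integrability gives $\sup_\delta\EE\tau^T_\delta\to0$.

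Take any sequence $\delta\to0$. Pass to a subsequence along which $G_\delta$ and $\sigma_\delta$ converge almost surely, and condition on all the weights. Along any further subsequence where the restriction of $\sigma_\delta$ to the $T$-good vertices converges, Lemma \ref{lem:chaos} applies to this restriction. The discarded part of $M_\delta$ has conditional expected mass $\tau^T_\delta$. The discarded part of $M_\gamma$ has expected mass $\lim\tau^T_\delta$. So for a bounded Lipschitz function $\Psi$ of $M(f)$ and finitely many test functionals,
\[
\big|\EE[\Psi(h_\delta,M_\delta(f))\mid c]-\EE\Psi(h,M_\gamma(f))\big|\le C\tau_\delta^T+o(1)\qquad\text{almost surely}.
\]
Take expectations and let $T\to\infty$. As $M_\gamma(f)$ is a function of $h$, the convergence holds jointly for all $f\in C_c(D)$. Finally $\EE M_\delta(\{x\})=|C_x|$, so no mass escapes to $\partial D$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:area}]
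Let $c$ have law $\mu_{A_\delta}$, and couple it with weights $c^\infty\le c$ of law $\mu$. Fix $r>2\operatorname{diam}D$. Let $Y_x$ be the value at $(x,x)$ of the Green function of the disk $B(x,r)$ for the weights $c^\infty$. Then $Y_x\ge G_\delta(x,x)$. By symmetry, the law of $Y_x$ does not depend on $x$. Let $B$ be a disk with $3B\subset D$. We claim that for a uniformly chosen black vertex $x\in B$,
\begin{equation}\label{eq:crad}
Y_x-G_\delta(x,x)-\log\frac r{\crad(x)}\to0\quad\text{in probability}.
\end{equation}

Let $g$ and $g^\infty$ be the Green functions of $2B$ for $c$ and $c^\infty$. For fixed weights, the difference of the Green functions of two domains containing $x$ is harmonic near $x$. Apply Proposition \ref{prop:Gconv} on a small circle about $x$, and then the maximum principle. This shows that $G_\delta(x,x)-g(x,x)$ and $Y_x-g^\infty(x,x)$ converge to their continuous counterparts, whose difference is $\log(r/\crad(x))$. So it suffices to show that $g^\infty(x,x)-g(x,x)\to0$.

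Put $r_e=1+\dist(e,x)/\delta$ and $q=(2+\beta)/\beta$. The variational formula for $g(x,x)$ and H\"older's inequality give
\begin{align*}
0\le g^\infty(x,x)-g(x,x)&\le\frac1{2\pi}\sum_e(c_e-c^\infty_e)(dg_x^\infty)_e^2\\
&\le\Big(\sum_er_e^\beta|dg^\infty_x|_e^{2+\beta}\Big)^{1-1/q}\Big(\sum_e\frac{(c_e-c_e^\infty)^q}{r_e^2}\Big)^{1/q},
\end{align*}
with sums over the rhombi meeting $2B$. By Proposition \ref{prop:green}(b), the first sum on the last line has expectation at most $|\log\delta|^C$. Take a disk patch $P\subset3B$ with $O(1/\delta)$ boundary sides that contains these rhombi. On $P$, both laws lie between $\mu_P^{\rm free}$ and $\mu_P$. Corollary \ref{cor:pin} gives $\EE\sum(c_e-c_e^\infty)\le C\delta^{-3/2}|\log\delta|$. The average of $r_e^{-2}$ over $x$ is $O(\delta^2|\log\delta|)$. So the second sum is at most $\delta^{1/2}|\log\delta|^C$ with probability tending to one. This proves \eqref{eq:crad}.

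Put $z_\delta=r^{-\gamma^2/2}\,\EE e^{\gamma^2Y_x/2}$. The variables $e^{\gamma^2Y_x/2}/z_\delta$ are uniformly integrable by Proposition \ref{prop:exp}. Hence $\EE e^{\gamma h_\delta(x)}/z_\delta$ is bounded, and by \eqref{eq:crad} it converges to $\crad(x)^{\gamma^2/2}$ in measure on $D$. Since $\EE M_\delta(\{x\})=|C_x|$, Theorem \ref{thm:LQG} gives
\[
z_\delta^{-1}\sum_x|C_x|e^{\gamma h_\delta(x)}\delta_x\to\crad^{\gamma^2/2}M_\gamma .
\]
All faces have the same area, and $R_x^2=\delta^2e^{\gamma h_\delta(x)}$ for $\gamma=2b$. So we may take $Z_\delta=\pi\delta^2z_\delta/|C_x|$.
\end{proof}

\end{document}
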